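\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\ra}{\rightarrow}
\newcommand{\vn}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Asymptotics of the Carath\'eodory metric on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the Carath\'eodory and Teichm\"uller distances at large scales.
On the universal Teichm\"uller space, we prove that they differ by at most $\frac12\log 8$.
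On the Teichm\"uller space of an arbitrary hyperbolic Riemann surface, we prove that they are
bi-Lipschitz equivalent, with a constant independent of the surface.
Both results come from bounds on the dilatation of a circle homeomorphism in terms of its Grunsky norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the unit disk, with the Poincar\'e distance normalized by $d_\D(0,r)=\tanh^{-1}r$.
Let $X=\D/\Gamma$ be a hyperbolic Riemann surface and $\T(X)$ its Teichm\"uller space.
When $\Gamma$ is trivial, we get the {\em universal Teichm\"uller space} $\T(\D)$.

The {\em Carath\'eodory distance} between $p,p'\in\T(X)$ is
$$d_C(p,p')=\sup_\Psi d_\D(\Psi(p),\Psi(p')),$$
where $\Psi$ runs over holomorphic maps $\T(X)\ra\D$.
It is bounded above by the Kobayashi distance $d_K$, which equals the Teichm\"uller distance by theorems of Royden and Gardiner (see \cite{GL}).
Markovic \cite{Ma} discovered that $d_C$ can be strictly smaller than $d_K$.

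In this paper, we ask how much smaller it can be. Our main result is that on the universal Teichm\"uller space the difference is bounded.

\vspace{2mm}
{\bf Theorem \ref{Main}.} {\em On $\T(\D)$ we have
$$d_K-\tfrac12\log 8\;\leq\; d_C\;\leq\; d_K.$$}

No such statement holds for closed surfaces of genus at least two, where the difference grows linearly along almost every geodesic (Proposition \ref{Drift}).
However, the {\em ratio} of the two distances is bounded on all Teichm\"uller spaces at once.

\vspace{2mm}
{\bf Theorem \ref{All}.} {\em There are absolute constants $A,B$ so that, on the Teichm\"uller space of every hyperbolic Riemann surface,
$$d_K\leq 2\,d_C+B\qquad\text{and}\qquad d_C\leq d_K\leq A\,d_C.$$}

The key tool in the proof of Theorem \ref{Main} is a substitute for the square root of a quadratic differential with odd-order zeros (see Section \ref{Example}).
We construct it by sorting trajectories into levels, an idea taken from Gy\'arf\'as's work \cite{Gy} on coloring intersection graphs of chords.

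\subsection{The Carath\'eodory and Kobayashi metrics on Teichm\"uller space}\label{Teich}

Kra \cite{Kr} showed that $d_C=d_K$ on each Teichm\"uller disk whose quadratic differential has only even-order zeros.
Markovic \cite{Ma} found disks on which equality fails, for every closed surface of genus at least two.
Gekhtman and Markovic \cite{GM} extended this to all finite-type surfaces with $\dim\T(X)\geq2$.
They also proved the converse of Kra's theorem in dimension two, using Gekhtman's analysis \cite{Ge} of the translation flow on holomorphic maps out of the poly-plane.
Further cases of the converse are due to Lin and Su \cite{LS} and to Apisa, Aygun, Novikov and Zimmer \cite{AANZ}.
Lin and Markovic \cite{LM} proved that $d_C\neq d_K$ for surfaces not of finite type, with seven possible exceptions.

These results concern the set where the two distances are equal. Less is known about lower bounds for $d_C$.
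Earle \cite{Ea} proved that $d_C$ is complete in the finite-type case.
The Bers embedding shows that the {\em infinitesimal} Carath\'eodory and Kobayashi metrics agree up to a factor of 3
(see \cite{LSY}, \cite{Ye} for comparisons with other metrics).
That estimate controls the lengths of paths. It does not give a linear lower bound for $d_C$ at large scales,
since such a bound requires a single bounded function which separates two distant points efficiently.
To our knowledge, no linear lower bound uniform in the surface has been proved before.

\subsection{Dirichlet energy and the Grunsky norm}\label{Energy}

A point of $\T(X)$ is represented by the boundary map $h:S^1\ra S^1$ of a quasiconformal map $f:\D\ra\D$ which is {\em equivariant},
in the sense that $f\Gamma f^{-1}$ is Fuchsian.
Two boundary maps represent the same point $[h]$ if they differ by post-composition with a M\"obius transformation.
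Let $K(h)$ be the least dilatation of a quasiconformal extension of $h$, and $K_\Gamma(h)$ the least dilatation of an equivariant one. Then
$$d_K([\id],[h])=\tfrac12\log K_\Gamma(h).$$
A change of base surface is a biholomorphism. So in comparing $d_C$ and $d_K$, we may always assume that one of the two points is $[\id]$.

For a continuous $u:S^1\ra\R$, let $E(u)$ be the Dirichlet integral of its harmonic extension.
Let $M(h)$ be the least $M\geq1$ such that
\begin{equation}\label{M}
M^{-1}E(u)\leq E(u\circ h)\leq M\,E(u)
\end{equation}
for all such $u$. Quasi-invariance of the Dirichlet integral gives Ahlfors' inequality $M(h)\leq K(h)$; see \cite{Ah}.

Let $\kappa(h)\in[0,1)$ be the norm of the Grunsky matrix of the univalent function associated to $h$.
The following is classical. It is due to Schiffer \cite{Sc} and K\"uhnau \cite{Ku2}, who identified $1/\kappa$ with the first Fredholm eigenvalue of the corresponding quasicircle;
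for its use in estimating $d_C$, see \cite{Sh}, \cite{Kru}. We recall the definitions and the proof in the Appendix.

\begin{Proposition}\label{Gr}
For $[h]\in\T(X)$,
$$M(h)\leq\frac{1+\kappa(h)}{1-\kappa(h)}\leq e^{2d_C([\id],[h])}.$$
\end{Proposition}

We thus need a converse to Ahlfors' inequality.
The Beurling--Ahlfors extension \cite{BA} provides one, but the resulting bound on $K(h)$ is exponential in $M(h)$.
We prove the linear bound
\begin{equation}\label{Eight}
K(h)\leq 8\,M(h).
\end{equation}
In the language of univalent functions, if $k=\frac{K(h)-1}{K(h)+1}$ is the Teichm\"uller norm, then
$$1-k\;\leq\;1-\kappa\;\leq\;8\,(1-k).$$

{\em Remark}: K\"uhnau \cite{Ku1} showed that $\kappa<k$ is possible, so the constant in \eqref{Eight} cannot be 1. We do not know its best value.

\subsection{Equivariant extensions}\label{EE}

Theorem \ref{All} rests on the inequality
\begin{equation}\label{Square}
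K_\Gamma(h)\leq C\,M(h)^2,
\end{equation}
with $C$ an absolute constant. It has the following consequence.

\vspace{2mm}
{\bf Corollary \ref{Ext}.} {\em If $[h]\in\T(X)$ and $h$ has a $K$-quasiconformal extension, then it has an equivariant $CK^2$-quasiconformal extension.}
\vspace{2mm}

The barycentric extension of Douady and Earle \cite{DE} gives a bound exponential in $K$,
and McMullen \cite{Mc} showed that $K_\Gamma(h)$ can exceed $K(h)$.
In Proposition \ref{Sharp}, we show that the exponent 2 in Corollary \ref{Ext}, and hence in \eqref{Square}, is optimal.

{\em Remark}: We do not know whether the factor 2 in Theorem \ref{All} is optimal.
Proposition \ref{Sharp} says that the Grunsky functionals alone cannot improve it.

\subsection{The case of a simple zero}\label{Example}

A {\em natural coordinate} for a holomorphic quadratic differential $q$ is a local coordinate $\zeta=x+iy$ in which $q=d\zeta^2$.
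If $q$ is a square on $\D$, then $x$ and $y$ are globally defined harmonic functions.
The Teichm\"uller map determined by $q$ changes their energies by exactly its dilatation, and so $M=K$.
This is the mechanism behind Kra's theorem.

Now let $q=z\,dz^2$ on $\C$. Then $dx$ and $dy$ are defined only up to sign.
The vertical trajectories issuing from $0$ cut the plane into three sectors, and so do the horizontal ones.
Going around the origin, we enter six sectors, alternately of the two kinds, each overlapping the next.
We can choose a branch of $dx$ on each sector of the first kind and a branch of $dy$ on each sector of the second kind.
But $dx\wedge dy$ cannot be positive on all six overlaps, because $\sqrt z$ changes sign.

Vector coefficients remove the difficulty. Continue $\sqrt z$ once around the origin, and attach to the successive sectors unit vectors in $\R^2$,
each obtained from the last by a rotation through $\pi/6$. After one turn, both the vector and $\sqrt z$ have changed sign.
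We get closed $\R^2$-valued forms $a\,dx$ and $b\,dy$ with $\langle a,b\rangle=\sqrt3/2$ almost everywhere.
The main point of this paper is that the same can be done with any number of zeros, and the inner product does not deteriorate.

\subsection{Outline}

In Section \ref{Cuts}, we prove a combinatorial lemma about two families of arcs in a disk. In Section \ref{Roots}, we use it to prove

{\bf Proposition \ref{Root}.} {\em For every nonzero polynomial quadratic differential on $\C$, there are locally Lipschitz maps $u,v:\C\ra\R^N$
with $du=a\,dx$ and $dv=b\,dy$, where $|a|,|b|\leq1$ and $\langle a,b\rangle=1/\sqrt8$ almost everywhere.}

In Section \ref{MR}, we apply this to a Hamilton sequence and obtain \eqref{Eight} and Theorem \ref{Main}.

The construction of $u$ and $v$ is not equivariant, so other surfaces require a different argument.
In Section \ref{Harm}, we use harmonic measure to associate to $h$ an equivariant many-valued map of the disk, whose values have area $O(M(h))$.
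In Section \ref{Avg}, we average over trajectories to obtain \eqref{Square} and Theorem \ref{All}.
Section \ref{Fin} contains the two results on surfaces of finite type mentioned above.

\section{Orienting cross-cuts}\label{Cuts}

A {\em cross-cut system} is a finite set of smooth, embedded, oriented arcs in a closed disk, each colored red or blue, such that:
\begin{itemize}
\item each arc meets the boundary circle exactly in its two endpoints, and all endpoints are distinct;
\item arcs of the same color are disjoint;
\item arcs of different colors meet at most once, and do so transversally.
\end{itemize}
If $c$ crosses $c'$, we set $\vn(c,c')=\vn(c',c)=1$ when the blue tangent vector followed by the red tangent vector is a positive frame.
Otherwise we set it equal to $-1$.

\begin{Lemma}\label{Chord}
For every cross-cut system, there are an integer $N$ and vectors $a_c\in\R^N$, one for each arc, so that $|a_c|\leq1$ and
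$$\langle a_c,a_{c'}\rangle=\frac{\vn(c,c')}{\sqrt8}\qquad\text{whenever $c$ crosses $c'$.}$$
\end{Lemma}

\noindent{\em Proof}:
Form the graph whose vertices are the arcs and whose edges are the crossings.
Its components can be treated separately, so assume it is connected.
Fix an arc $c_0$, and define the {\em level} of an arc to be its distance from $c_0$ in the graph.
The graph is bipartite, so the levels of two crossing arcs differ by exactly one.

For $k\geq0$, remove from the circle the endpoints of all arcs of level at most $k$. Let $\mathcal P_k$ be the set of intervals which remain.
We make two observations about an arc $c$ of level $k$.
\begin{enumerate}
\item If $k\geq1$, the head and tail of $c$ lie in {\em different} intervals $G^+(c),G^-(c)\in\mathcal P_{k-1}$.
Indeed, $c$ crosses an arc of level $k-1$, whose endpoints separate those of $c$.
\item If $k\geq2$, one of the two closed intervals of the circle joining the endpoints of $c$ lies in a {\em single} interval $G(c)\in\mathcal P_{k-2}$.
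Indeed, the union of the arcs of level at most $k-2$ is connected and misses $c$, so it lies on one side of $c$.
Take the interval on the other side, and call it $I(c)$.
\end{enumerate}

Choose an orthonormal system consisting of a vector $e_*$ and vectors $e_{k,G}$ for $G\in\mathcal P_k$, with $k$ up to the largest level.
Let $L_k$ be the span of the $e_{k,G}$. Put $L_{-1}=\R e_*$ and $L_{-2}=0$.
For an arc $c$ of level $k$, we define $p_c\in L_{k-1}$ and $s_c\in L_{k-2}$ by
$$
p_c=\begin{cases} e_*/\sqrt2 & k=0,\\ \left(e_{k-1,G^+(c)}-e_{k-1,G^-(c)}\right)/\sqrt2 & k\geq1,\end{cases}
\qquad
s_c=\begin{cases} 0&k=0,\\ \vn(c_0,c)\,e_*&k=1,\\ \delta(c)\,e_{k-2,G(c)}&k\geq2.\end{cases}
$$
Here $\delta(c)=\pm1$ is the value of $\vn(\cdot,c)$ on an arc of the other color which crosses $c$ toward the side bounded by $I(c)$.
This sign depends only on $c$. Set
$$a_c=(p_c+s_c)/\sqrt2.$$
Since $p_c$ and $s_c$ are orthogonal and have norm at most 1, we have $|a_c|\leq1$.

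Suppose $c$ has level $k$ and crosses an arc $c'$ of level $k+1$.
Then $a_c\in L_{k-1}\oplus L_{k-2}$ and $a_{c'}\in L_k\oplus L_{k-1}$. So
$$\langle a_c,a_{c'}\rangle=\tfrac12\langle p_c,s_{c'}\rangle,$$
and it suffices to show $\langle p_c,s_{c'}\rangle=\vn(c,c')/\sqrt2$.
This is clear for $k=0$. For $k\geq1$, exactly one endpoint of $c$ lies in $I(c')\subset G(c')\in\mathcal P_{k-1}$.
By (1), the other endpoint is not in $G(c')$.
If the first endpoint is the head of $c$, then $\langle p_c,s_{c'}\rangle=\delta(c')/\sqrt2$ and $\vn(c,c')=\delta(c')$.
If it is the tail, both quantities change sign. \qed

\section{Square roots of polynomial differentials}\label{Roots}

We use three standard facts about trajectories; see \cite{St}.
\begin{enumerate}
\item[(T1)] For a holomorphic quadratic differential on a simply connected domain,
a regular horizontal trajectory and a regular vertical trajectory meet at most once.
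\item[(T2)] In the same setting, an arc of a trajectory is a shortest path between its endpoints in the metric $|q|^{1/2}$.
\item[(T3)] Let $q$ be a nonconstant polynomial. The vertical trajectories of $q\,dz^2$ which end at zeros cut $\C$ into finitely many {\em vertical domains}.
A natural coordinate maps each one conformally onto a vertical strip or half-plane.
Every trajectory in such a domain tends to $\infty$ at both ends and is eventually transverse to the circles $|z|=R$.
The same holds with ``horizontal'' in place of ``vertical.''
\end{enumerate}

\begin{Proposition}\label{Root}
Let $q$ be a nonzero polynomial. There are an integer $N$ and locally Lipschitz maps $u,v:\C\ra\R^N$ with the following property.
Near almost every point, in a natural coordinate $x+iy$ for $q\,dz^2$,
$$du=a\,dx,\qquad dv=b\,dy,$$
where $a,b$ are constant vectors with $|a|,|b|\leq1$ and $\langle a,b\rangle=1/\sqrt8$.
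\end{Proposition}

Changing the sign of the natural coordinate changes the signs of both $a$ and $b$, so the condition does not depend on the coordinate.

\vspace{2mm}
\noindent{\em Proof}:
If $q$ is constant, take $u=x$ and $v=y/\sqrt8$. Assume it is not.

On each vertical domain $V$, fix a natural coordinate $\zeta_V$. Choose one vertical trajectory $r_V\subset V$ and orient it by increasing $\im\zeta_V$.
On each horizontal domain $H$, fix a natural coordinate $\zeta_H$. Choose one horizontal trajectory $b_H\subset H$ and orient it by increasing $\re\zeta_H$.
Color the $r_V$ red and the $b_H$ blue. By (T1) and (T3), their intersections with a large closed disk form a cross-cut system which contains all the crossings.
Let $a_V$ and $a_H$ be the vectors which Lemma \ref{Chord} assigns to $r_V$ and $b_H$.

We claim that if $V$ meets $H$, then $r_V$ crosses $b_H$ and
\begin{equation}\label{Sign}
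d\zeta_H=\vn(r_V,b_H)\,d\zeta_V\quad\text{on }V\cap H.
\end{equation}
Let $p\in V\cap H$. The horizontal trajectory through $p$ stays in $H$ and runs all the way across $V$.
So a segment of it joins $p$ to a point of $r_V$ within $V\cap H$.
From there, $r_V$ stays in $V$ and runs all the way across $H$, so it reaches $b_H$ within $V\cap H$.
Thus $p$ is joined in $V\cap H$ to the unique point of $r_V\cap b_H$.
The ratio $d\zeta_H/d\zeta_V=\pm1$ is locally constant, and at that point it equals $\vn(r_V,b_H)$. This proves the claim.

Consider the $\R^N$-valued 1-form equal to $a_V\,\re\,d\zeta_V$ on each $V$.
It is locally bounded. It is closed in the sense of distributions, by Stokes' theorem, because $\re\,d\zeta_V$ vanishes along the vertical trajectories bounding $V$.
So it is the differential of a locally Lipschitz map $u$.
In the same way, there is a $v$ with $dv=a_H\,\im\,d\zeta_H$ on each $H$.

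Almost every point lies in some $V\cap H$. There, in the coordinate $\zeta_V$, equation \eqref{Sign} gives $a=a_V$ and $b=\vn(r_V,b_H)\,a_H$.
So $\langle a,b\rangle=1/\sqrt8$. \qed

\section{The main result}\label{MR}

We recall the Hamilton--Krushkal condition (see \cite{GL}).
Let $f$ be an extension of $h$ with least dilatation, let $\mu=f_{\bar z}/f_z$, and let $k=\|\mu\|_\infty$.
Then there are holomorphic functions $q_n$ on $\D$ with
\begin{equation}\label{HK}
\int_\D|q_n|=1,\qquad\int_\D\mu\,q_n\ra k.
\end{equation}
Polynomials are dense in the space of integrable holomorphic functions on $\D$, so we may take the $q_n$ to be polynomials.

\begin{Theorem}\label{Main}
Every quasisymmetric $h:S^1\ra S^1$ satisfies $K(h)\leq8M(h)$. Consequently, on $\T(\D)$,
$$d_K-\tfrac12\log8\leq d_C\leq d_K.$$
\end{Theorem}

\noindent{\em Proof}:
Let $f,\mu,k,q_n$ be as above, so that $K(h)=\frac{1+k}{1-k}$.
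Fix $n$, and let $u,v$ be the maps given by Proposition \ref{Root} for $q_n$.
Write $E(u)$ for the sum of the energies of the components $u_j|_{S^1}$, and similarly for $v$.

Since $dx\wedge dy$ is the area form of $q_n\,dz^2$,
$$\sum_j\int_\D du_j\wedge dv_j=\frac1{\sqrt8}\int_\D|q_n|=\frac1{\sqrt8}.$$
The left side depends only on the boundary values of $u$ and $v$.
Replacing both maps by the harmonic extensions of their boundary values and applying Cauchy--Schwarz, we get $\frac18\leq E(u)E(v)$.
By the Dirichlet principle, $E(v)\leq\int_\D|b|^2|q_n|\leq1$. Therefore
\begin{equation}\label{Low}
\tfrac18\leq E(u)\leq M(h)\,E(u\circ h^{-1}).
\end{equation}

To bound the right side, we use $u\circ f^{-1}$ as an extension of $u\circ h^{-1}$.
Put $\nu_n=\mu q_n/|q_n|$. Almost everywhere, $u_z=\frac12a\sqrt{q_n}$ and $u_{\bar z}=\frac12a\overline{\sqrt{q_n}}$.
The chain rule gives
\begin{equation}\label{Up}
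E(u\circ h^{-1})\leq\int_\D|\nabla(u\circ f^{-1})|^2
=4\int_\D\frac{|u_{\bar z}-\mu u_z|^2}{1-|\mu|^2}
\leq\int_\D\frac{|1-\nu_n|^2}{1-|\nu_n|^2}\,|q_n|.
\end{equation}
By \eqref{HK},
$$\int_\D|\nu_n-k|^2\,|q_n|\leq2k^2-2k\re\int_\D\mu\,q_n\ra0.$$
The function $\nu\mapsto|1-\nu|^2/(1-|\nu|^2)$ is Lipschitz on $\{|\nu|\leq k\}$ and equals $1/K(h)$ at $\nu=k$.
So the right side of \eqref{Up} tends to $1/K(h)$. Combined with \eqref{Low}, this gives $K(h)\leq8M(h)$.

Finally, by Proposition \ref{Gr},
$$d_C([\id],[h])\geq\tfrac12\log M(h)\geq\tfrac12\log K(h)-\tfrac12\log8=d_K([\id],[h])-\tfrac12\log8.\eqno\qed$$

{\em Remark}: The theorem also holds on $\T(X)$ when $X$ is an annulus or a punctured disk.
In those cases $\Gamma$ is amenable, so $K_\Gamma=K$ by \cite{Mc}.

\vspace{2mm}
Let $\H$ be the upper half-plane, and let $\tau:\H\ra\T(X)$ be a holomorphic isometric embedding.
The distances agree on $\tau(\H)$ exactly when some holomorphic $\Psi:\T(X)\ra\H$ satisfies $\Psi\circ\tau=\id$.
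Theorem \ref{Main} says that in $\T(\D)$ a weak form of such a retraction always exists.

\begin{Corollary}\label{Ret}
For every holomorphic isometric embedding $\tau:\H\ra\T(\D)$, there is a holomorphic $\Psi:\T(\D)\ra\H$ with $\Psi(\tau(i))=i$ and
$$\im\Psi(\tau(\lambda))\geq\tfrac18\im\lambda\qquad\text{for all }\lambda\in\H.$$
\end{Corollary}

\noindent{\em Proof}:
The holomorphic maps $\Psi:\T(\D)\ra\H$ with $\Psi(\tau(i))=i$ form a compact set under pointwise convergence.
For $t\geq1$, let $\mathcal F_t$ be the closed subset on which $\im\Psi(\tau(it))\geq t/8$.
It is nonempty by Theorem \ref{Main}: take an extremal function for $d_C(\tau(i),\tau(it))$ and rotate it about $i$.
By the Schwarz lemma, $\im\Psi(\tau(it))/t$ is nonincreasing in $t$. So the sets $\mathcal F_t$ are nested and have a common point $\Psi$.
The angular derivative of $\Psi\circ\tau$ at $\infty$ is then at least $\frac18$, and Julia's lemma gives the inequality. \qed

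\section{Comparing harmonic measures}\label{Harm}

In this section and the next, lengths and areas in $\D$ refer to the hyperbolic metric of curvature $-1$, unless a flat metric is specified.
We write $dA$ for hyperbolic area. Fix a quasisymmetric $h$ and put $M=M(h)$.

Let $\omega_z$ be harmonic measure on $S^1$ seen from $z\in\D$. Define
$$m(z,w)=\inf_I\left[\omega_z(S^1\setminus I)+\omega_w(h(I))\right],$$
where $I$ runs over the proper arcs of $S^1$.
Replacing $I$ by $S^1\setminus h(I)$, we see that the definition is unchanged if we exchange $z$ with $w$ and $h$ with $h^{-1}$.
For $0<\alpha\leq\frac13$, set
$$\Phi_\alpha(z)=\{w\in\D\mid m(z,w)\geq\alpha\}.$$
We think of $\Phi_\alpha$ as a many-valued extension of $h$. It is modeled on Guirardel's core of a pair of trees \cite{Gu}.

\begin{Lemma}\label{Basic}
\leavevmode
\begin{enumerate}
\item If $z',w'$ are within distance 1 of $z,w$ respectively, then $m(z',w')\geq m(z,w)/e$.
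\item Each $\Phi_\alpha(z)$ is nonempty and convex.
\item If $f$ is a quasiconformal extension of $h$, then $\inf_z m(z,f(z))>0$.
\end{enumerate}
\end{Lemma}

\noindent{\em Proof}:
Part (1) is Harnack's inequality.

For (2), cut $S^1$ into three arcs of $\omega_z$-measure $\frac13$.
There is a point $w$ from which their images also have measure $\frac13$.
For any arc $I$, the interior of one of the three lies in $I$ or in its complement. So $m(z,w)\geq\frac13$.
Next, for an arc $J$ and $0<t\leq\frac12$, the set $\{w\mid\omega_w(J)\geq t\}$ is the closed $r(t)$-neighborhood of the half-plane spanned by $J$,
where $r(t)$ depends only on $t$. These sets are convex, and $\Phi_\alpha(z)$ is an intersection of them.

For (3), use M\"obius transformations to arrange $z=f(z)=0$.
By Mori's theorem, $h^{-1}$ then has a modulus of continuity depending only on the dilatation of $f$.
So $\omega_0(h(I))$ is bounded below whenever $\omega_0(I)\geq\frac12$. \qed

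\vspace{2mm}
The next estimate is where we use the definition of $M$.

\begin{Lemma}\label{Area}
There is a constant $C(\alpha)$, depending only on $\alpha$, so that for all $z$ and $w$,
$$\area\Phi_\alpha(z)\leq C(\alpha)M,\qquad\area\{z'\mid w\in\Phi_\alpha(z')\}\leq C(\alpha)M.$$
\end{Lemma}

\noindent{\em Proof}:
By symmetry it suffices to prove the first bound, and we may assume $z=0$. Let $r=r(\alpha/2)$.

We first bound the diameter. Suppose $w,w'\in\Phi_\alpha(0)$ are at distance $D>2r$.
Draw the perpendiculars to the segment $[w,w']$ at distance $r$ from each end.
They cut off disjoint half-planes containing $w$ and $w'$, spanned by arcs $J$ and $J'$.
We have $\omega_w(S^1\setminus J)=\alpha/2$. Since $m(0,w)\geq\alpha$, it follows that $\omega_0(h^{-1}J)\geq\alpha/2$. The same holds for $J'$.

Map $\D$ conformally to a horizontal strip of width $\pi$ so that $[w,w']$ goes into the center line.
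The region between the perpendiculars becomes a rectangle of length $D-2r$.
So there is a continuous $u$ on $S^1$, equal to 0 on $J$ and 1 on $J'$, with $E(u)\leq\pi/(D-2r)$.
On the other hand, Douglas' formula gives
$$E(u\circ h)=\frac1{2\pi}\iint_{S^1\times S^1}\frac{|u(h(s))-u(h(t))|^2}{|s-t|^2}\,|ds||dt|\geq\frac{\pi\alpha^2}4.$$
By \eqref{M}, we conclude that
$$\diam\Phi_\alpha(0)\leq D_0:=2r+4M/\alpha^2.$$

Now cut $S^1$ into $n=\lceil2/\alpha\rceil$ equal arcs $I_j$. Let $P$ be the ideal $n$-gon whose vertices are the endpoints of the $h(I_j)$.
Every $w\in\Phi_\alpha(0)$ satisfies $\omega_w(S^1\setminus h(I_j))\geq\alpha/2$ for all $j$.
So $w$ lies in $P$ or within distance $r$ of one of its sides.
A set of diameter at most $D_0$ in the $r$-neighborhood of a geodesic has area at most $2D_0\sinh r$. Hence
$$\area\Phi_\alpha(0)\leq(n-2)\pi+2nD_0\sinh r.$$
Since $M\geq1$, this is at most $C(\alpha)M$. \qed

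\vspace{2mm}
Suppose now that $[h]\in\T(X)$. Let $\Gamma'=h\Gamma h^{-1}$ and $Y=\D/\Gamma'$.
We identify functions on $X$ and $Y$ with invariant functions on $\D$.
The function $m$ is invariant under the diagonal action of $\Gamma\cong\Gamma'$. So the formula
$$S_\alpha\varphi(z)=\int_{\Phi_\alpha(z)}\varphi\,dA$$
takes nonnegative functions on $Y$ to nonnegative functions on $X$.

\begin{Lemma}\label{Schur}
$\|S_\alpha\varphi\|_{L^2(X)}\leq C(\alpha)M\,\|\varphi\|_{L^2(Y)}$.
\end{Lemma}

\noindent{\em Proof}:
By Cauchy--Schwarz and the first bound of Lemma \ref{Area},
$$\int_X(S_\alpha\varphi)^2\,dA\leq C(\alpha)M\iint_{\{m\geq\alpha\}/\Gamma}\varphi(w)^2\,dA(z)\,dA(w).$$
Compute the double integral using a fundamental domain for $\Gamma'$ in the variable $w$.
By the second bound of Lemma \ref{Area}, it is at most $C(\alpha)M\int_Y\varphi^2\,dA$. \qed

\section{Averaging over trajectories}\label{Avg}

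We now run the length-area argument from Teichm\"uller's uniqueness theorem, with $\Phi_\alpha$ in the role of the competing map.

A {\em Teichm\"uller map} $X\ra Y$ of dilatation $K$ has the form $x+iy\mapsto K^{1/2}x+iK^{-1/2}y$
in natural coordinates for holomorphic quadratic differentials $q$ on $X$ and $q'$ on $Y$, each of area 1.
The points of $\T(X)$ represented by such maps are dense.
For $X$ of finite type, this follows from Teichm\"uller's theorem.
In general, it follows from Strebel's frame mapping criterion and Lakic's theorem that Strebel points are dense \cite{La}, \cite{GL}.
(If $\T(X)$ is a point, there is nothing to prove below.)

\begin{Proposition}\label{Quad}
There is an absolute constant $C$ so that $K_\Gamma(h)\leq C\,M(h)^2$ for every $X=\D/\Gamma$ and every $[h]\in\T(X)$.
\end{Proposition}

\noindent{\em Proof}:
We have $M(h')\leq M(h)\,K(h'\circ h^{-1})$, so both sides are continuous on $\T(X)$.
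We may therefore assume that $h$ is the boundary map of a lift $f$ of a Teichm\"uller map, with dilatation $K$ and differentials $q,q'$.
We need to show $\sqrt K\leq CM$ for an absolute $C$.

Let $\rho$ and $\rho'$ be the densities of $|q|^{1/2}$ and $|q'|^{1/2}$ with respect to hyperbolic length. Then
$$\|\rho\|_{L^2(X)}=\|\rho'\|_{L^2(Y)}=1.$$
Let $d'$ be the distance on $\D$ defined by the lift of $|q'|^{1/2}$.

Since $|q'|^{1/2}$ is subharmonic in local coordinates, $\rho'(w)$ is at most an absolute constant times the integral of $\rho'$ over the unit ball about $w$.
Integrating along a hyperbolic geodesic segment, we see that the $|q'|^{1/2}$-length of the segment is at most $C_0$ times the integral of $\rho'$ over its 1-neighborhood.
Here $C_0$ is absolute. By parts (1) and (2) of Lemma \ref{Basic}, it follows that
\begin{equation}\label{Diam}
d'(w,w')\leq C_0\,S_{\alpha/e}\,\rho'(z)\qquad\text{for all }w,w'\in\Phi_\alpha(z).
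\end{equation}
By part (3), there is a $\beta\in(0,\frac13]$ with $f(z)\in\Phi_\beta(z)$ for all $z$. Define
$$\sigma=C_0\,S_{1/(3e^2)}\,\rho',\qquad\eta=C_0\,S_{\beta/e}\,\rho'.$$
By Lemma \ref{Schur}, $\|\sigma\|_{L^2(X)}\leq CM$ with $C$ absolute, and $\|\eta\|_{L^2(X)}<\infty$.

Let $z(t)$ be a horizontal trajectory of the lift of $q$, parameterized by hyperbolic arclength.
Fix a positive integer $T$, and choose $w_j\in\Phi_{1/3}(z(j))$ for $j=0,\ldots,T$.
Both $w_j$ and $w_{j+1}$ lie in $\Phi_{1/(3e)}(z(j))$. Both $w_j$ and $f(z(j))$ lie in $\Phi_\beta(z(j))$.
The image $f(z(t))$ is a horizontal trajectory of $q'$, so it is a shortest path for $d'$ by (T2).
Thus \eqref{Diam} and the triangle inequality give
\begin{equation}\label{Chain}
\sqrt K\int_0^T\rho(z(t))\,dt=d'\big(f(z(0)),f(z(T))\big)\leq\eta(z(0))+\sum_{j=0}^{T-1}\sigma(z(j))+\eta(z(T)).
\end{equation}

Let $\hat X$ be the set of hyperbolic unit vectors on $X$ which are horizontal for $q$. It is a double cover of the complement of the zeros.
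Motion along trajectories at unit hyperbolic speed defines a flow on $\hat X$.
The hyperbolic metric is complete, so the flow is defined for all time, except on the countably many trajectories which end at zeros.
It preserves the product of $dt$ with the transverse measure $|dy|$.
Since $|dx|=\rho\,dt$ and $|dx||dy|=\rho^2dA$, this product is $\rho\,dA$.

Integrate \eqref{Chain} over $\hat X$ with respect to $\frac12\rho\,dA$. By invariance of the measure and Cauchy--Schwarz,
$$T\sqrt K=T\sqrt K\int_X\rho^2\,dA\leq T\int_X\sigma\rho\,dA+2\int_X\eta\rho\,dA\leq T\,CM+2\|\eta\|_{L^2(X)}.$$
Divide by $T$ and let $T\ra\infty$. \qed

\vspace{2mm}
Since $M(h)\leq K(h)$, we obtain

\begin{Corollary}\label{Ext}
There is an absolute constant $C$ so that $K_\Gamma(h)\leq C\,K(h)^2$ for all $[h]\in\T(X)$.
\end{Corollary}

\begin{Theorem}\label{All}
There are absolute constants $A,B$ so that, on the Teichm\"uller space of every hyperbolic Riemann surface,
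$$d_K\leq2\,d_C+B\qquad\text{and}\qquad d_C\leq d_K\leq A\,d_C.$$
\end{Theorem}

\noindent{\em Proof}:
Propositions \ref{Quad} and \ref{Gr} give
$$d_K([\id],[h])=\tfrac12\log K_\Gamma(h)\leq\log M(h)+\tfrac12\log C\leq2\,d_C([\id],[h])+\tfrac12\log C.$$
This is the first inequality. It implies $d_K\leq(2+4B)\,d_C$ whenever $d_C\geq\frac14$.

For small distances, we use the Bers embedding based at one of the two points (see \cite{GL}). Let $\phi$ be the image of the other point.
By Nehari's bound, the image of $\T(X)$ lies in the ball of radius 6. So linear functionals give $\tanh d_C\geq\|\phi\|/6$.
If $\|\phi\|<2$, the Ahlfors--Weill extension gives $\tanh d_K\leq\|\phi\|/2$.
Hence $\tanh d_K\leq3\tanh d_C$, and so $d_K\leq7\,d_C$ whenever $d_C\leq\frac14$. \qed

\section{Surfaces of finite type}\label{Fin}

In this section, we show that neither the additive bound of Theorem \ref{Main} nor the linear bound \eqref{Eight} has an equivariant analogue.

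\begin{Proposition}\label{Drift}
Let $X$ have finite type, with $\dim_\C\T(X)\geq2$. There is a constant $c\in[\frac12,1)$ so that,
for almost every unit-speed Teichm\"uller ray $\gamma$,
$$\lim_{t\ra\infty}\frac{d_C(\gamma(0),\gamma(t))}t=c.$$
\end{Proposition}

\noindent{\em Proof}:
The Teichm\"uller flow on unit-area quadratic differentials over moduli space is ergodic with respect to a probability measure of full support in the Lebesgue class \cite{Mas}, \cite{Ve}.
The functions $F_t(\gamma)=d_C(\gamma(0),\gamma(t))$ are continuous, are 1-Lipschitz in $t$, and form a subadditive cocycle over this flow.
By Kingman's theorem, $F_t/t$ converges almost everywhere to a constant $c\leq\int F_1$.
Theorem \ref{All} gives $c\geq\frac12$.

By \cite{Ma} and \cite{GM}, some Teichm\"uller disk is not a holomorphic retract, and on such a disk $d_C<d_K$ for all pairs of distinct points.
So $F_1<1$ on a nonempty open set. Since $F_1\leq1$ everywhere, $c<1$. \qed

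\begin{Proposition}\label{Sharp}
There are closed surfaces $X_n=\D/\Gamma_n$ of a fixed genus and points $[h_n]\in\T(X_n)$, for $n\geq3$, with
$$K_{\Gamma_n}(h_n)=n^2,\qquad K(h_n)\leq Cn\log^2n.$$
\end{Proposition}

\noindent{\em Proof}:
Throughout, $C$ denotes constants independent of $n$.

Tile the hyperbolic plane by regular right-angled hexagons, and let $W$ be the group generated by reflections in the sides.
Call the complete geodesics in the tiling {\em walls}.
Labeling the sides of one hexagon alternately divides the walls into two $W$-invariant families, which we call horizontal and vertical.
The dual cell complex $\Sigma$ has one square for each crossing of two walls, and six squares at each vertex.
Give each square coordinates $(s,t)\in[0,1]^2$ in which the horizontal wall is $t=\frac12$ and the vertical wall is $s=\frac12$.
The squares along a wall form an infinite strip.

Let $\Sigma_1$ be the flat surface obtained by making each square a $1\times n$ rectangle, with coordinate $s+int$.
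Let $\Sigma_2$ be obtained by making each square an $n\times1$ rectangle, with coordinate $ns+it$.
Pass to the quotient by a fixed torsion-free, orientation-preserving subgroup of finite index in $W$.
The identity $\Sigma_1\ra\Sigma_2$ descends to a Teichm\"uller map of dilatation $n^2$ between closed surfaces.
Uniformizing $\Sigma_1$ and $\Sigma_2$, we get $X_n$ and $h_n$ with $K_{\Gamma_n}(h_n)=n^2$.

By Theorem \ref{Main}, it suffices to show $M(h_n)\leq Cn\log^2n$. We claim that
\begin{equation}\label{Pair}
\left|\int_\Sigma du\wedge dv\right|\leq C\sqrt n\,\log n
\end{equation}
whenever $u$ is harmonic on $\Sigma_1$, $v$ is harmonic on $\Sigma_2$, and both have energy 1.
This is enough. Indeed, given $u$ with continuous boundary values, let $\tilde u$ be the harmonic function on $\Sigma_2$ with the same boundary values.
Take $v$ to be the conjugate of $\tilde u$, scaled to have energy 1.
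Then the left side of \eqref{Pair} is the square root of the energy of $\tilde u$. The same argument applies with $\Sigma_1$ and $\Sigma_2$ exchanged.

The energies of $u$ and $v$ are $\int(nu_s^2+u_t^2/n)$ and $\int(v_s^2/n+nv_t^2)$. So $\int|u_sv_t|\leq1$.
To estimate the other term of $du\wedge dv$, define for each square $Q$
$$U_Q=\int_0^1\sup_s|u_t|\,dt,\qquad V_Q=\int_0^1\sup_t|v_s|\,ds.$$
Then $\int_Q|u_tv_s|\leq U_QV_Q$.

Let $e_Q$ be the energy of $u$ on the squares which touch $Q$, so that $\sum_Qe_Q\leq C$.
Let $e_S$ be its energy on the horizontal strip $S$ containing $Q$.
In flat coordinates $(x,y)\in[0,1]\times[0,n]$ on $Q$, we have $U_Q\leq\int_0^n\sup_x|\nabla u|\,dy$. Put $\delta=\min(y,n-y)$.
\begin{itemize}
\item Where $\delta\leq1$, we have $|\nabla u|\leq C\delta^{-1/3}\sqrt{e_Q}$. This is the interior gradient estimate,
applied in a uniformizing coordinate near the vertices, whose cone angle is $3\pi$. So this range contributes at most $C\sqrt{e_Q}$ to $U_Q$.
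\item Where $\delta\geq1$, the mean value property on a disk of radius $\delta$ gives $|\nabla u|\leq C\sqrt{e_S}/\delta$.
So this range contributes at most $C\sqrt{e_S}\log n$. Using unit disks and Cauchy--Schwarz instead, it contributes at most $C\sqrt{n\,e_Q}$.
\end{itemize}
Hence, if $\mathcal S$ is any set of squares with boundedly many in each horizontal strip,
\begin{equation}\label{Sums}
\sum_QU_Q^2\leq Cn,\qquad\sum_{Q\in\mathcal S}U_Q^2\leq C\log^2n.
\end{equation}
The same bounds hold for $V_Q$, with vertical strips in place of horizontal ones.

Finally, fix a point $o$ of the hyperbolic plane lying on no wall.
At a crossing $p$, the segment $[p,o]$ makes an angle of at least $\pi/4$ with one of the two walls. Assign the square at $p$ to that wall.
By the formula for the angle of parallelism, $p$ is within distance $\sinh^{-1}1$ of the projection of $o$ to that wall.
So each wall is assigned boundedly many squares.
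Split $\sum_QU_QV_Q$ according to whether $Q$ is assigned to a horizontal or a vertical wall, and apply Cauchy--Schwarz and \eqref{Sums} to each part.
This proves \eqref{Pair}. \qed

\section{Appendix: Grunsky functionals}\label{App}

Let $f$ be a quasiconformal extension of $h$. Let $w$ be the quasiconformal map of the sphere which has the same Beltrami coefficient as $f$ on $\D$,
is conformal on $\{|z|>1\}$, and satisfies $w(z)=z+O(1/z)$ at $\infty$. The {\em Grunsky coefficients} are defined by
$$\log\frac{w(z)-w(\zeta)}{z-\zeta}=-\sum_{m,n\geq1}\alpha_{mn}z^{-m}\zeta^{-n}.$$
They depend only on $[h]$, are holomorphic on $\T(\D)$, and vanish at $[\id]$.
The {\em Grunsky norm} $\kappa(h)$ is the operator norm on $\ell^2$ of the symmetric matrix $(\sqrt{mn}\,\alpha_{mn})$.
The Grunsky inequalities state that $\kappa\leq1$.

\vspace{2mm}
\noindent{\em Proof of Proposition \ref{Gr}}:
For a finitely supported unit vector $\xi\in\ell^2$, put $\Psi_\xi=\sum\sqrt{mn}\,\alpha_{mn}\xi_m\xi_n$.
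This is a holomorphic map $\T(\D)\ra\D$ vanishing at $[\id]$, and it restricts to a holomorphic map on $\T(X)$.
Since the matrix is symmetric, $\kappa=\sup_\xi|\Psi_\xi|$. So $\kappa(h)\leq\tanh d_C([\id],[h])$, which is the second inequality.

For the first, let $\Omega=w(\D)$, and write $\|\sum c_nz^n\|^2=\pi\sum|n||c_n|^2$.
Given a nonconstant polynomial $F$, decompose $F\circ w=P+N$ on $\{|z|>1\}$, where $P$ is a polynomial and $N$ vanishes at $\infty$.
For the $m$th Faber polynomial, $P=z^m$ and $N=m\sum_n\alpha_{mn}z^{-n}$. By linearity, $\|N\|\leq\kappa\|P\|$ for every $F$.

The curve $\partial\Omega$ has area zero. So by the area formula, the Dirichlet integral of $\re F$ over $\Omega$ is $\|P\|^2-\|N\|^2$.
On $S^1$ we have $\re F\circ w=\re(P+\overline N)$, and $\overline N$ has only positive frequencies. So $E(\re F\circ w)=\|P+\overline N\|^2$.
The ratio of the second quantity to the first lies between $\frac{1-\kappa}{1+\kappa}$ and $\frac{1+\kappa}{1-\kappa}$.

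The map $g=w\circ f^{-1}:\D\ra\Omega$ is conformal, and $w=g\circ h$ on $S^1$.
So the two quantities are $E(u)$ and $E(u\circ h)$ for $u=\re F\circ g$.
Polynomials are dense in the Bergman space of a Jordan domain, so such $u$ are dense in the energy norm.
Composition with $h$ is bounded in that norm. Hence \eqref{M} holds with $M=\frac{1+\kappa}{1-\kappa}$. \qed

\end{document}
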